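\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{assumption}{Assumption}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\def\E{\mathrm{E}}\def\bbP{\mathbb{P}}\def\R{\mathbb{R}}
\def\bs{\mathbf{s}}\def\bt{\mathbf{t}}
\def\cM{\mathcal{M}}\def\cI{\mathcal{I}}\def\cC{\mathcal{C}}
\def\cT{\mathcal{T}}\def\cE{\mathcal{E}}\def\cN{\mathcal{N}}
\def\cV{\mathcal{V}}\def\tS{\widetilde{S}}

\begin{document}

\title{Identification and Efficient Estimation in Static and Dynamic Censored
Panel Models with Fixed Effects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the semiparametric efficiency bound for the censored panel-data
regression model with fixed effects and construct an estimator that attains it.
The results hold for any fixed number of periods, both in the static model of
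Honor\'e (1992) and in the dynamic model of Honor\'e (1993) with an
autoregressive coefficient in $[0,1)$. We give an explicit family of moment
conditions and prove that it is complete. We show that, with conditionally
i.i.d.\ errors, the dynamic model is point identified under the same rank
condition as the static one, so that time effects and discrete regressors are
allowed. The bound is the same for conditionally i.i.d.\ errors as for
exchangeable errors. For the static model we also find the bound under
stationarity alone. A one-step estimator attains each bound and comes with a
consistent variance estimator. It requires no smoothness in the regressors.
Trimmed least squares and trimmed least absolute deviations can miss the bound
by an arbitrarily large factor.
\end{abstract}

\section{Introduction}

When the outcome in a short panel is censored, differencing does not remove the
fixed effect. Honor\'e (1992) overcame this difficulty by trimming pairs of
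observations until they are symmetric again. His trimmed least squares (TLS) and
trimmed least absolute deviations (TLAD) estimators became the standard tools
for the model, and Chetverikov, S{\o}rensen, and Honor\'e (2026) recently
settled the form of their asymptotic variances. Two more basic questions have,
to our knowledge, remained open. It is not known how small the asymptotic
variance of an estimator can be in this model. And once a lagged outcome is
included, as in Honor\'e (1993), it is not known whether the coefficients are
identified in a specification with time effects.

We answer both questions for the model
\begin{equation}\label{eq:model}
Y_t=\max\{0,Y_t^*\},\qquad
Y_t^*=\gamma_0Y_{t-1}+X_t^\top\beta_0+\alpha+\varepsilon_t,\qquad t=1,\dots,T,
\end{equation}
with $T\geqslant2$ fixed, regressors $X_t\in\R^K$, fixed effect $\alpha$, and
errors $\varepsilon_t$. In the \emph{static} model, $\gamma_0=0$ is known,
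$Y_0\equiv0$, and $\theta_0:=\beta_0$. In the \emph{dynamic} model,
$\gamma_0\in[0,1)$ is unknown, $Y_0\geqslant0$ is observed, and
$\theta_0:=(\gamma_0,\beta_0^\top)^\top$. The distributions of the fixed effect
and the errors are unknown and may depend on the regressors in any way.

The first result describes all moment conditions that exchangeable errors imply
(Theorem \ref{thm:complete}). Choose two ordered lists of $k$ dates. Restrict
attention to values of the shocks that would produce uncensored outcomes on
either list, whatever happens at the remaining dates. On that region, the two
vectors of residuals have the same distribution. We prove that these comparisons
generate every valid moment function. They can also be written as bounded
functions that are twice differentiable in the parameter, so the kinks analyzed
by Chetverikov et al.\ (2026) do not arise.

The second result is global and local identification of the dynamic model
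(Theorem \ref{thm:ident}). Apart from second moments, the only requirement on
the regressors is that their differences have full rank. We use the fact that
conditionally i.i.d.\ errors produce a bivariate density that is a positive
semidefinite kernel. A false autoregressive coefficient that preserves the
symmetry of this kernel reverses the sign of its cross derivative at a point
that we can locate.

The third result is the efficiency bound (Theorem \ref{thm:bound}), together
with an estimator that attains it (Theorem \ref{thm:estimator}). The estimator
takes one ridge-regularized GMM step from a preliminary estimate. One
deterministic choice of tuning sequences works for all data generating processes
(DGPs) that satisfy our assumptions. Theorem \ref{thm:stationary} gives the same
conclusions for the static model with stationary errors, which may be serially
dependent.

We do not treat negative autoregressive coefficients or unit roots. Nor do we
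derive the bound for the smaller model in which the errors are known to be
independent of the regressors and the fixed effect. All results concern
first-order asymptotics.

Section \ref{sec:moments} covers moment conditions and identification, and
Section \ref{sec:efficiency} covers efficiency. Comparisons with earlier work
follow the relevant theorems. Appendices \ref{app:moments} and
\ref{app:efficiency} contain the proofs, and Appendix \ref{app:tools} collects
the tools they share.

\paragraph{Notation.} Let $[T]:=\{1,\dots,T\}$, and let $[T]_k$ be the set of
ordered $k$-tuples of distinct elements of $[T]$. For $\bs\in[T]_k$ and
$u\in\R^T$, put $u_\bs:=(u_{s_1},\dots,u_{s_k})$. A subset of $[T]$ is identified
with its increasing tuple, and $\pi$ ranges over the permutations $[T]_T$. Norms
are Euclidean or Frobenius. We write $x^+:=\max\{0,x\}$ and $x^-:=(-x)^+$,
coordinatewise for vectors. On any Euclidean space, $\cT$ is the countable family
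of functions $x\mapsto\cos(\xi^\top x)$ and $x\mapsto\sin(\xi^\top x)$ with
rational $\xi$. Conditional densities are taken to be jointly measurable.

\section{Moment Conditions and Identification}\label{sec:moments}

\subsection{Assumptions}

Write $X:=(X_1,\dots,X_T)$, $V:=(X,Y_0)$, $W:=(V,\alpha)$, and
$U_t:=\alpha+\varepsilon_t$. The data are $n$ independent copies of
$Z:=(V,Y_1,\dots,Y_T)$. Let $P$ be the law of $Z$ and $Q$ that of $(V,U)$. We
call $\theta$ \emph{admissible} if $\gamma\in[0,1)$. In the static model,
$\gamma=0$ throughout. The literature uses three nested models for the errors.
Conditional on $W$, the vector $(\varepsilon_1,\dots,\varepsilon_T)$ is
absolutely continuous and its components are
\begin{itemize}
\item[] (IID) independent and identically distributed,
\item[] (EXC) exchangeable, or
\item[] (STA) identically distributed.
\end{itemize}
Nothing else is known about the joint law of $W$ and the errors. We postpone STA
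to Section \ref{sec:stationary}. The following assumptions concern the true DGP.

\begin{assumption}[\textbf{Exchangeability}]\label{as:exc}
The DGP belongs to EXC.
\end{assumption}

\begin{assumption}[\textbf{Smoothness}]\label{as:smooth}
With probability one, the conditional density $q(\cdot\mid V)$ of $U$ is strictly
positive and continuously differentiable on $\R^T$, and its marginal densities
of all orders are bounded on bounded sets.
\end{assumption}

Let $\ell:=-\nabla_u\log q(U\mid V)$. Put $N:=1+\|V\|$ in the static model and
$N:=1+\|Z\|$ in the dynamic model.

\begin{assumption}[\textbf{Integrability}]\label{as:int}
$\E[N^2]<\infty$ and $\E[N^2\|\ell\|^2]<\infty$.
\end{assumption}

\begin{assumption}[\textbf{Rank of Regressors}]\label{as:rank}
If $X_1^\top\eta=\dots=X_T^\top\eta$ almost surely, then $\eta=0$.
\end{assumption}

\begin{assumption}[\textbf{Dynamic Model Only}]\label{as:dyn}
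Given $W$, the errors are i.i.d.\ with a strictly positive and continuously
differentiable density $f_W$, and $f_W$ and $|f_W'|$ are bounded by a constant.
If $T=2$, then in addition $f_W$ does not depend on $Y_0$, and the support of
$Y_0$ given $(X,\alpha)$ contains a half-line.
\end{assumption}

Assumptions \ref{as:smooth} and \ref{as:int} are a finite Fisher information
condition. They hold, for example, if $\E\|W\|^2<\infty$ and the errors are
i.i.d.\ normal or logistic and independent of $W$. No continuity of $q$ in $V$ is
needed. The static model needs no moments of $\alpha$ or $\varepsilon_t$. When
$T\geqslant3$, the support of the initial condition is unrestricted.

\subsection{Moment Conditions in Honor\'e (1992, 1993)}

Define the residuals $e_t(\theta):=Y_t-\gamma Y_{t-1}-X_t^\top\beta$. Then
\begin{equation}\label{eq:resid}
e_t(\theta_0)=\max\{U_t,c_t\},\qquad
c_t:=-\gamma_0Y_{t-1}-X_t^\top\beta_0\leqslant-X_t^\top\beta_0 .
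\end{equation}
For dates $s\neq t$ and $c:=\max\{-X_s^\top\beta_0,-X_t^\top\beta_0\}$, the pair
$(\max\{U_s,c\},\max\{U_t,c\})$ can therefore be computed from $Z$ and
$\theta_0$. It is exchangeable given $V$, so its antisymmetric functions have
conditional mean zero. This recensoring idea is due to Honor\'e (1992, 1993); see
also Arellano and Honor\'e (2001) and Honor\'e and Hu (2004). The TLS and TLAD
scores use the difference of the pair and the sign of that difference.

\subsection{A Complete Set of Moment Conditions}

For $\bs\in[T]_k$ and $v\in\R^k$, define $y^\bs(v;\theta)$ by $y_0^\bs:=Y_0$ and
\[
y_t^\bs:=\begin{cases}
\gamma y^\bs_{t-1}+X_t^\top\beta+v_j,&t=s_j,\\
0,&t\text{ is not in }\bs.
\end{cases}
\]
Let
\[
R_\bs(\theta):=\{v\in\R^k: y_t^\bs(v;\theta)>0\text{ for all $t$ in }\bs\}.
\]
These objects depend on $V$, which we suppress. Shocks in $R_\bs$ produce
positive outcomes at the dates $\bs$ even if all other dates are censored. Since
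$\gamma\geqslant0$, this is the worst case, and so the event $U_\bs\in R_\bs$ is
observable (Lemma \ref{lem:mono}).

Let $\omega(y):=(y^+)^3\exp(-y)$ and
$w_\bs(v;\theta):=\prod_{j=1}^k\omega(y^\bs_{s_j}(v;\theta))$. This weight is
positive exactly on $R_\bs(\theta)$. For $k\in[T]$, $\bs,\bt\in[T]_k$, and
$\psi\in\cT$, define
\begin{equation}\label{eq:moments}
m(Z,\theta):=\Psi(e_\bs(\theta))-\Psi(e_\bt(\theta)),\qquad
\Psi(v):=w_\bs(v;\theta)\,w_\bt(v;\theta)\,\psi(v,V).
\end{equation}
Enumerate these functions as $m_1,m_2,\dots$. Let $\cM$ be the closed linear span
of the $m_j(\cdot,\theta_0)$ in $L^2(P)$. Write $y(u)$ for the outcomes that
\eqref{eq:model} produces when $U=u$.

\begin{thm}[\textbf{Completeness}]\label{thm:complete}
Every $m_j(Z,\theta)$ has mean zero under every DGP in EXC with admissible
parameter $\theta$. Under Assumptions \ref{as:exc} and \ref{as:smooth}, the
following are equivalent for $\phi\in L^2(P)$:
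\begin{enumerate}
\item[(i)] $\phi\in\cM$.
\item[(ii)] $\phi(Z)$ has mean zero under every DGP in EXC with parameter
$\theta_0$ whose law of $(V,U)$ has a bounded density with respect to $Q$.
\item[(iii)] $\sum_\pi\phi(V,y(U_\pi))=0$ almost surely.
\end{enumerate}
If the true DGP belongs to IID, then EXC can be replaced by IID in (ii).
\end{thm}

Thus conditional independence yields no moment equalities beyond those that
follow from exchangeability. In the static model with $T=2$, the space $\cM$
consists of Honor\'e's antisymmetric functions. For $T\geqslant3$ it also
contains comparisons such as $\bs=(1,2)$ against $\bt=(1,3)$, in which an outcome
serves as an instrument for two other periods.

\begin{rem}[\textbf{Comparison with Functional Differencing}]
Bonhomme (2012) and Bonhomme, Dano, and Graham (2025) characterize moment
functions as solutions to integral equations when the error distribution is
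parametric. Condition (iii) is the counterpart of those equations for unknown
error distributions. The substance of Theorem \ref{thm:complete} is that
\eqref{eq:moments} solves it completely. The proof uses an inclusion-exclusion
expansion in the spirit of Hoeffding's decomposition, indexed by the set of
uncensored dates.\hfill$\diamondsuit$
\end{rem}

\subsection{Identification}

Conditional independence does yield inequalities. To see why they help, ignore
censoring and let $U_1$ and $U_2$ have correlation $\varrho>0$ given $V$. At
$\gamma=\gamma_0+\kappa$, the first two residuals equal $U_1$ and
$U_2-\kappa U_1$ up to functions of $V$. Their variances agree at $\kappa=0$, but
also at $\kappa=2\varrho$. At the false root, their correlation is $-\varrho$.
Censoring hides these moments, so our proof uses a local version of the sign
reversal.

Let $a:=\min\{2,T-1\}$, $b:=a+1$, and $H:=(V,Y_{a-1})$. For each rational linear
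combination $\psi$ of elements of $\cT$, define
\begin{equation}\label{eq:ineq}
r(Z,\theta):=\chi(e_a(\theta))\,\chi(e_b(\theta)),\qquad
\chi(v):=\omega(v+X_a^\top\beta)\,\omega(v+X_b^\top\beta)\,\psi(v,H).
\end{equation}
In the dynamic model, enumerate these functions as $r_1,r_2,\dots$. In the static
model, set $r_j:=0$.

\begin{thm}[\textbf{Global and Local Identification}]\label{thm:ident}
Every DGP with admissible parameter $\theta$, in EXC for the static model and in
IID for the dynamic model, satisfies
\begin{equation}\label{eq:system}
\E[m_j(Z,\theta)]=0\quad\text{and}\quad\E[r_j(Z,\theta)]\geqslant0\quad
\text{for all }j.
\end{equation}
Under Assumptions \ref{as:exc}--\ref{as:dyn}:
\begin{enumerate}
\item[(i)] $\theta_0$ is the only admissible solution to \eqref{eq:system}, and
hence is point identified.
\item[(ii)] If $\E[\nabla_\theta m_j(Z,\theta_0)]^\top h=0$ for all $j$, then
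$h=0$.
\end{enumerate}
\end{thm}

\begin{rem}[\textbf{Comparison with Honor\'e and Hu (2004)}]
Honor\'e (1993) derived orthogonality conditions for the dynamic model. Honor\'e
and Hu (2004) gave conditions under which such equations have a unique solution.
They require regressor differences to have support around zero, which excludes
time dummies; see Honor\'e (2002). Khan, Ponomareva, and Tamer (2016), Gao and
Wang (2024), and Chesher, Rosen, and Zhang (2024, 2026) study identified sets
under other restrictions on the errors or on the censoring. Hu and Shiu (2018)
obtain point identification from completeness conditions on a specified family of
densities. Theorem \ref{thm:ident} specifies no error distribution and applies
even when $X_t$ consists of time dummies alone.\hfill$\diamondsuit$
\end{rem}

\section{Efficient Estimation}\label{sec:efficiency}

\subsection{The Efficiency Bound}

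Let $D_t:=X_t$ in the static model and $D_t:=(Y_{t-1},X_t^\top)^\top$ in the
dynamic model. Define
\[
S:=\E\Big[\sum_{t=1}^TD_t\ell_t\,\Big|\,Z\Big],\qquad
\tS:=\Pi_\cM S,\qquad \cI:=\E[\tS\tS^\top],
\]
where $\Pi_\cM$ projects each coordinate orthogonally onto $\cM$. The vector $S$
is the score for $\theta$ when $Q$ is known.

A \emph{path} in a model is a family $P_\delta$, for small $\delta\geqslant0$, of
laws of $Z$ generated by that model with parameter $\theta_0+\delta h$. We
require that $P_0=P$ and that the family be differentiable in quadratic mean
(DQM) with some score $\varsigma$:
\[
\int\Big(\frac{\sqrt{dP_\delta}-\sqrt{dP}}{\delta}
-\tfrac12\varsigma\sqrt{dP}\Big)^2\to0\quad\text{as }\delta\downarrow0 .
\]
An estimator $\check\theta$ is \emph{regular} if the law of
$\sqrt n(\check\theta-\theta_0)-h$ under sampling from $P_{1/\sqrt n}$ converges
to the same limit along every path.

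\begin{thm}[\textbf{Efficiency Bound}]\label{thm:bound}
Let Assumptions \ref{as:exc}--\ref{as:dyn} hold. Let the model be EXC, or IID if
the true DGP belongs to it. Then $\cI$ is nonsingular, and:
\begin{enumerate}
\item[(i)] The limit law of any regular estimator is the convolution of
$\cN(0,\cI^{-1})$ with some distribution.
\item[(ii)] For any estimator $\check\theta$ and any loss $\mathcal L\geqslant0$
with closed, convex, and symmetric sublevel sets,
\[
\sup_{\mathcal F}\liminf_{n\to\infty}\max_{\mathcal F}\,
\E_{P_{1/\sqrt n}}\big[\mathcal L\big(\sqrt n(\check\theta-\theta_0)-h\big)\big]
\geqslant\int\mathcal L\,d\cN(0,\cI^{-1}),
\]
where $\mathcal F$ ranges over finite collections of paths and the maximum is
over the paths in $\mathcal F$.
\end{enumerate}
\end{thm}

For the static model with $T=2$, the bound has a closed form. Let
$U_t^c:=\max\{U_t,c_1,c_2\}$. Each $m_j(Z,\theta_0)$ is a function of
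$(X,U_1^c,U_2^c)$ that is antisymmetric in the last two arguments. Conversely,
every square-integrable function of this kind satisfies Theorem
\ref{thm:complete}(iii). Projecting onto $\cM$ thus amounts to conditioning on
these variables and taking the antisymmetric part, which gives
\begin{equation}\label{eq:closed}
\tS=\tfrac12(X_1-X_2)\,\E[\ell_1-\ell_2\mid X,U_1^c,U_2^c].
\end{equation}

\subsection{Example}

Consider the static model with $T=2$, $K=1$, $\beta_0=0$, and $\alpha\equiv0$.
Let $\sigma>0$ be a random variable with finitely many values, and let
$X_1=\sigma+1$ and $X_2=\sigma$. Given $\sigma$, let the errors be i.i.d.\
$\cN(0,\sigma^2)$. The case $\sigma\equiv1$ is the design in Section 2.3 of
Chetverikov et al.\ (2026).

Here $\E[\ell_t\mid Z]$ equals $Y_t/\sigma^2$ if $Y_t>0$ and
$-\sqrt{2/\pi}/\sigma$ otherwise. Its variance given $\sigma$ is
$(1/2+1/\pi)/\sigma^2$. Equation \eqref{eq:closed} and Theorems 2.2 and 3.2 of
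Chetverikov et al.\ (2026) give the asymptotic variances
\[
\text{bound: }\frac{4\pi}{(\pi+2)\E[\sigma^{-2}]},\quad
\text{TLS: }4\Big(1-\frac1\pi\Big)\E[\sigma^2],\quad
\text{TLAD: }\frac{3\pi}{(1+2^{-1/2})^2(\E[\sigma^{-1}])^2}.
\]
For $\sigma\equiv1$ these are $2.44$, $2.73$, and $3.23$. The regressors are then
constant, so no choice of instruments closes the gap. If $\sigma=\epsilon$ with
probability $\epsilon$ and $\sigma=1$ otherwise, then the bound tends to zero as
$\epsilon\to0$, while the other two variances do not.

\subsection{Asymptotic Normality and Variance Estimation}

Let $\Theta$ be a known compact and convex set of admissible parameters that
contains $\theta_0$. The function $\omega$ and its first two derivatives are
bounded and continuous. Hence we can, and do, multiply each $m_j$ by a positive
constant so that
\begin{equation}\label{eq:scale}
|m_j|\leqslant2^{-j},\qquad\|\nabla_\theta m_j\|\leqslant2^{-j}N,\qquad
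\|\nabla_\theta^2m_j\|\leqslant2^{-j}N^2\qquad\text{on }\Theta .
\end{equation}
We scale the $r_j$ in the same way. The constants do not depend on the DGP.

Let $\mathbf m:=(m_1,\dots,m_{J_n})^\top$ and
$\mathbf r:=(r_1,\dots,r_{J_n})^\top$, and let bars denote sample averages. The
preliminary estimator is
\[
\widetilde\theta\in\operatorname*{argmin}_{\theta\in\Theta}\Gamma_n(\theta),
\qquad
\Gamma_n(\theta):=\|\overline{\mathbf m}(\theta)\|
+\|\overline{\mathbf r}(\theta)^-\| .
\]
Let $\widehat G$ be the Jacobian of $\overline{\mathbf m}$ at $\widetilde\theta$,
and let $\widehat\Omega$ be the sample average of
$\mathbf m\mathbf m^\top$ at $\widetilde\theta$. For $\lambda_n>0$, define
\begin{equation}\label{eq:estimator}
\widehat\cI:=\widehat G^\top(\widehat\Omega+\lambda_n\mathrm{Id})^{-1}\widehat G,
\qquad
\widehat\theta:=\widetilde\theta-\widehat\cI^{-1}\widehat G^\top
(\widehat\Omega+\lambda_n\mathrm{Id})^{-1}\overline{\mathbf m}(\widetilde\theta).
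\end{equation}

\begin{thm}[\textbf{Attainment of the Bound}]\label{thm:estimator}
Let Assumptions \ref{as:exc}--\ref{as:dyn} hold. Let $J_n\to\infty$ at any rate,
$\lambda_n\to0$, and $n\lambda_n^3\to\infty$. Then
\[
\sqrt n(\widehat\theta-\theta_0)
=\frac1{\sqrt n}\sum_{i=1}^n\cI^{-1}\tS(Z_i)+o_\bbP(1)
\rightsquigarrow\cN(0,\cI^{-1}).
\]
Moreover, $\widehat\theta$ is regular and $\widehat\cI\to_\bbP\cI$.
\end{thm}

One may take $\lambda_n=n^{-1/4}$. The theorem covers $\beta_0=0$, ties among the
indices $X_t^\top\beta_0$, and $\gamma_0=0$. Any $\sqrt n$-consistent estimator
with values in $\Theta$ may replace $\widetilde\theta$.

\begin{rem}[\textbf{Comparison with Earlier GMM Estimators}]
Charlier, Melenberg, and van Soest (2000) improve on Honor\'e (1992) by
estimating optimal instruments for given conditional moment restrictions. Their
estimator is efficient relative to those restrictions, whereas $\widehat\theta$
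is efficient relative to the model. The principle that GMM reaches the bound when
the moments span the efficient score is that of Newey (2004). The ridge weighting
follows Carrasco and Florens (2000). Our contribution is to find a spanning
family and to prove the identification and rank conditions that this method
needs.\hfill$\diamondsuit$
\end{rem}

\subsection{Relaxing Exchangeability}\label{sec:stationary}

In the static model, the functions \eqref{eq:moments} with $k=1$ are valid under
STA. They are of the type given by Arellano and Honor\'e (2001). Let $\cM_1$ be
their closed span at $\theta_0$.

\begin{thm}[\textbf{Efficiency under Stationarity}]\label{thm:stationary}
Consider the static model. Suppose that the DGP belongs to STA and satisfies
Assumptions \ref{as:smooth}--\ref{as:rank}. Then Theorems \ref{thm:ident},
\ref{thm:bound}, and \ref{thm:estimator} hold for the model STA, with the list
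$(m_j)$ restricted to $k=1$ and with $\cM$ replaced by $\cM_1$.
\end{thm}

At an exchangeable DGP, the information given up in order to allow serial
dependence is therefore the covariance matrix of $\Pi_\cM S-\Pi_{\cM_1}S$.

\section*{References}
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}\small
\item Arellano, M. and B. Honor\'e (2001): ``Panel data models: some recent
developments,'' \emph{Handbook of Econometrics}, 5, 3229--3296.
\item Bonhomme, S. (2012): ``Functional differencing,'' \emph{Econometrica}, 80,
1337--1385.
\item Bonhomme, S., K. Dano, and B. Graham (2025): ``Moment restrictions for
nonlinear panel data models with feedback,'' arXiv:2506.12569.
\item Carrasco, M. and J.-P. Florens (2000): ``Generalization of GMM to a
continuum of moment conditions,'' \emph{Econometric Theory}, 16, 797--834.
\item Charlier, E., B. Melenberg, and A. van Soest (2000): ``Estimation of a
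censored regression panel data model using conditional moment restrictions
efficiently,'' \emph{Journal of Econometrics}, 95, 25--56.
\item Chesher, A., A. Rosen, and Y. Zhang (2024): ``Robust analysis of short
panels,'' arXiv:2401.06611.
\item Chesher, A., A. Rosen, and Y. Zhang (2026): ``The projection solution to
the incidental parameter problem,'' arXiv:2607.10043.
\item Chetverikov, D., J. R.-V. S{\o}rensen, and B. Honor\'e (2026): ``Asymptotic
variance theory for trimmed least squares and trimmed least absolute deviations
in censored panel models with fixed effects,'' arXiv:2605.17052.
\item Gao, W. Y. and R. Wang (2024): ``Identification in nonlinear dynamic panel
models under partial stationarity,'' arXiv:2401.00264.
\item Honor\'e, B. (1992): ``Trimmed LAD and least squares estimation of
truncated and censored regression models with fixed effects,''
\emph{Econometrica}, 60, 533--565.
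\item Honor\'e, B. (1993): ``Orthogonality conditions for Tobit models with fixed
effects and lagged dependent variables,'' \emph{Journal of Econometrics}, 59,
35--61.
\item Honor\'e, B. (2002): ``Nonlinear models with panel data,''
\emph{Portuguese Economic Journal}, 1, 163--179.
\item Honor\'e, B. and L. Hu (2004): ``Estimation of cross sectional and panel
data censored regression models with endogeneity,'' \emph{Journal of
Econometrics}, 122, 293--316.
\item Hu, Y. and J.-L. Shiu (2018): ``Identification and estimation of
semi-parametric censored dynamic panel data models of short time periods,''
\emph{Econometrics Journal}, 21, 55--85.
\item Khan, S., M. Ponomareva, and E. Tamer (2016): ``Identification of panel
data models with endogenous censoring,'' \emph{Journal of Econometrics}, 194,
57--75.
\item Le Cam, L. and G. Yang (1988): ``On the preservation of local asymptotic
normality under information loss,'' \emph{Annals of Statistics}, 16, 483--520.
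\item Newey, W. (2004): ``Efficient semiparametric estimation via moment
restrictions,'' \emph{Econometrica}, 72, 1877--1897.
\item van der Vaart, A. (1998): \emph{Asymptotic Statistics}, Cambridge
University Press.
\end{list}

\appendix
\part*{Appendix}

\paragraph{Notation.} Let $\cC$ be the convex cone of finite sums of functions
$\prod_{t=1}^T\chi(u_t,V)$ with $\chi$ bounded, continuous, and nonnegative. For
$g\in\cC$ and $\delta\geqslant0$, put
\[
Q_{\delta,g}:=\frac{1+\delta g}{1+\delta\E[g]}\,Q .
\]
The letter $C$ denotes a finite constant that may change between uses.

\section{Proofs for Section \ref{sec:moments}}\label{app:moments}

\subsection{Proof of Theorem \ref{thm:complete}}

We use two lemmas, which are proved after the theorem.

\begin{lem}[\textbf{Observability}]\label{lem:mono}
Fix $V$, an admissible $\theta$, and $u\in\R^T$. Let $y$ and $e$ be the resulting
outcomes and residuals at $\theta$, and let $A(u):=\{t:y_t>0\}$.
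\begin{enumerate}
\item[(1)] If $u_\bs\in R_\bs$, then every date in $\bs$ belongs to $A(u)$.
\item[(2)] For $A=A(u)$, we have $u_A\in R_A$ and $y=y^A(u_A)$.
\item[(3)] If $\Psi$ vanishes outside $R_\bs$, then $\Psi(e_\bs)=\Psi(u_\bs)$.
\end{enumerate}
\end{lem}

\begin{lem}[\textbf{Tilting}]\label{lem:tilt}
If $Q$ arises from a DGP in EXC, then so does $Q_{\delta,g}$. The same holds for
IID.
\end{lem}

\begin{proof}[\textsc{Proof of Theorem \ref{thm:complete}}]
Under a DGP with parameter $\theta$, Lemma \ref{lem:mono}(3) gives
$m(Z,\theta)=\Psi(U_\bs)-\Psi(U_\bt)$. This has mean zero under EXC, which proves
the first claim. Bounded densities preserve $L^2(P)$ convergence, so (i) implies
(ii). Write $\Phi(u):=\phi(V,y(u))$ and omit $\theta_0$ from the notation.

\textbf{Step 1 ((ii) implies (iii)).} By Lemma \ref{lem:tilt}, either version of
(ii) gives
\begin{equation}\label{eq:orth}
\E[\phi g]=0\quad\text{for all }g\in\cC .
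\end{equation}
Let $\chi_1,\dots,\chi_T$ be bounded, continuous, and nonnegative. The polynomial
$x\mapsto\E[\phi\prod_t\sum_jx_j\chi_j(U_t,V)]$ vanishes on $[0,\infty)^T$. Its
coefficient on $x_1\cdots x_T$ is therefore zero. By exchangeability, that
coefficient is
\[
\E\Big[\Big(\sum_\pi\Phi(U_\pi)\Big)\prod_t\chi_t(U_t,V)\Big].
\]
Such products determine finite signed measures, so (iii) follows.

The remaining steps show that (iii) implies (i). Since $q>0$, (iii) says that
$\sum_\pi\Phi(u_\pi)=0$ for Lebesgue almost all $u$ and almost all $V$.

\textbf{Step 2 (Localization).} For $L\geqslant1$, let
$\cV_L:=\{\|V\|\leqslant L,\ \max_t|X_t^\top\beta_0|\leqslant L\}$. On $\cV_L$,
shocks bounded above by $L$ produce bounded outcomes. Hence there is a constant
$B_L$ that bounds the absolute values of the indices
$\gamma_0y_{t-1}+X_t^\top\beta_0$ for all such shocks. Consequently, on $\cV_L$,
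\begin{equation}\label{eq:compact}
v\in R_\bs\text{ and }\max_jv_j\leqslant L\quad\Longrightarrow\quad
v\in[-B_L,L]^k .
\end{equation}
Also, for such $v$, we have $y(u)=y^\bs(v)$ whenever $u_\bs=v$ and the other
coordinates of $u$ are at most $-B_L$.

Let $\cV_{L,M}$ be the part of $\cV_L$ on which $q\geqslant1/M$ on
$[-B_L-1,L]^T$ and each $k$-dimensional marginal of $q$ is at most $M$ on
$[-B_L,L]^k$. By Assumption \ref{as:smooth}, these sets exhaust $\cV_L$ up to a
null set as $M\to\infty$. By \eqref{eq:resid}, the events
$\{\max_te_t\leqslant L\}$ and $\{\max_tU_t\leqslant L\}$ coincide on $\cV_L$.
Therefore
\[
\phi\cdot\mathbf 1\{V\in\cV_{L,M}\}\,\mathbf 1\{\max_te_t\leqslant L\}
\]
is a function of $Z$ that still satisfies (iii). It converges to $\phi$ in
$L^2(P)$ as $M\to\infty$ and then $L\to\infty$. As $\cM$ is closed, we may
replace $\phi$ by this function.

\textbf{Step 3 (Expansion).} For $A\subseteq[T]$ with $|A|=k$, let
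$\Phi_A(v):=\phi(V,y^A(v))$ if $v\in R_A$, and $\Phi_A(v):=0$ otherwise. For
$A=\emptyset$ the condition $v\in R_A$ is vacuous. By \eqref{eq:compact},
$\Phi_A$ is supported in $[-B_L,L]^k$. Restricting the coordinates outside $A$ to
$[-B_L-1,-B_L]$ gives
\[
\E[\phi^2]\geqslant M^{-1}\E\int\Phi_A(v)^2\,dv
\geqslant M^{-2}\E[\Phi_A(U_A)^2].
\]
Define, by induction on $|A|$,
\[
\phi_A(u_A):=\mathbf 1\{u_A\in R_A\}
\Big(\Phi_A(u_A)-\sum_{A'\subsetneq A}\phi_{A'}(u_{A'})\Big).
\]
Each $\phi_A(U_A)$ is square integrable, and $\phi_A$ vanishes outside $R_A$. By
Lemma \ref{lem:mono}(1), $\phi_A(u_A)=0$ unless $A\subseteq A(u)$. By Lemma
\ref{lem:mono}(2), the terms with $A\subseteq A(u)$ sum to $\Phi(u)$. Thus
\begin{equation}\label{eq:expansion}
\Phi(u)=\sum_{A\subseteq[T]}\phi_A(u_A)\quad\text{for all }u .
\end{equation}

\textbf{Step 4 (Separation of orders).} For any ordering $\bs$ of $A$, define
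$\phi_\bs$ by $\phi_\bs(u_\bs)=\phi_A(u_A)$. It vanishes outside $R_\bs$. Put
$F_k:=\sum_{\bs\in[T]_k}\phi_\bs$ and $F_0:=\phi_\emptyset$. Summing
\eqref{eq:expansion} over permutations yields
\begin{equation}\label{eq:sym}
\sum_{j=0}^T(T-j)!\sum_{|A|=j}F_j(u_A)=0\quad\text{for almost all }u .
\end{equation}
We show by induction on $k\geqslant0$ that $F_k=0$ almost everywhere. Suppose
that this holds for all $j<k$. Take $L'\geqslant L$, let
$u_1,\dots,u_k\leqslant L'$, and let $u_{k+1},\dots,u_T<-B_{L'}$. By
\eqref{eq:compact}, every term in \eqref{eq:sym} with $A\not\subseteq[k]$
vanishes. The terms with $A\subsetneq[k]$ vanish by hypothesis. Hence $F_k=0$
almost everywhere on $(-\infty,L']^k$, and $L'$ was arbitrary.

\textbf{Step 5 (Pairing).} Fix $k\geqslant1$ and order the set $[T]_k$. Let
$\bt(v)$ be the first $\bt$ with $v\in R_\bt$, if there is one. Put
$\psi_{\bs\bt}(v):=\phi_\bs(v)\mathbf 1\{\bt(v)=\bt\}$. Then
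$\sum_\bt\psi_{\bs\bt}=\phi_\bs$, and Step 4 gives $\sum_\bs\psi_{\bs\bt}=0$
almost everywhere. Therefore, almost surely,
\[
\sum_{|A|=k}\phi_A(U_A)=\frac1{k!}\sum_{\bs}\phi_\bs(U_\bs)
=\frac1{k!}\sum_{\bs,\bt}\big(\psi_{\bs\bt}(U_\bs)-\psi_{\bs\bt}(U_\bt)\big).
\]
The function $\psi_{\bs\bt}$ vanishes where $w_\bs w_\bt=0$. It is square
integrable under the common law of $(U_\bs,V)$ and $(U_\bt,V)$. By Lemma
\ref{lem:dense}, each summand on the right belongs to $\cM$. Since
$\phi_\emptyset=0$, \eqref{eq:expansion} gives $\phi\in\cM$.
\end{proof}

\begin{proof}[\textsc{Proof of Lemma \ref{lem:mono}}]
We have $y_t\geqslant0$ and $y_t\geqslant\gamma y_{t-1}+X_t^\top\beta+u_t$. Since
$\gamma\geqslant0$, induction gives $y_t\geqslant y_t^\bs(u_\bs)$ for all $t$,
which proves (1). For $A=A(u)$, the recursions for $y$ and $y^A(u_A)$ coincide,
which proves (2). For (3), note that $e_\bs=u_\bs$ if all dates in $\bs$ lie in
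$A(u)$. Otherwise, (1) gives $u_\bs\notin R_\bs$. The shock vector $e$ generates
the same outcomes as $u$, so (1) also gives $e_\bs\notin R_\bs$.
\end{proof}

\begin{proof}[\textsc{Proof of Lemma \ref{lem:tilt}}]
Since $g$ is symmetric in $u$, $U$ is exchangeable given $V$ under
$Q_{\delta,g}$. Taking a zero fixed effect gives a DGP in EXC. Now suppose that,
given $W$, the $U_t$ are i.i.d. Tilting the law of $(W,U)$ by one product
$\prod_t\chi(U_t,V)$ changes the law of $W$ and makes the common conditional
density proportional to $\chi$ times the old one. It preserves conditional
independence. So $Q_{\delta,g}$ arises from a finite mixture of DGPs in IID.
Encode $\alpha$ and the mixture label in one real number $\alpha'$ by a Borel
injection, and put $\varepsilon_t':=U_t-\alpha'$. These errors are i.i.d.\ given
$(V,\alpha')$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:ident}}

In the dynamic model, let $\bar f_W(u):=f_W(u-\alpha)$. Given $H$, the pair
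$(U_a,U_b)$ has the symmetric density
\[
\rho(u,u'):=\E[\bar f_W(u)\bar f_W(u')\mid H],
\]
computed from a regular conditional distribution of $W$. By Assumption
\ref{as:dyn} and bounded convergence, $\rho$, $\partial_1\rho$, $\partial_2\rho$,
and $\partial_1\partial_2\rho$ are continuous, and
\begin{equation}\label{eq:cross}
\partial_1\partial_2\rho(u,u)=\E[\bar f_W'(u)^2\mid H]\geqslant0 .
\end{equation}
Put $\bar c(\theta):=\max\{-X_a^\top\beta,-X_b^\top\beta\}$. The next lemma is
proved after the theorem.

\begin{lem}[\textbf{Non-Degeneracy}]\label{lem:flat}
Let Assumption \ref{as:dyn} hold. Let $\zeta$ and $y^\circ$ be measurable real
functions of $X$, and put $u^\circ:=(1-\gamma_0)Y_{a-1}+\zeta$. Then, with
positive probability, $Y_{a-1}>y^\circ$ and
$\partial_1\partial_2\rho(u^\circ,u^\circ)>0$.
\end{lem}

\begin{proof}[\textsc{Proof of Theorem \ref{thm:ident}}]
The equalities in \eqref{eq:system} are part of Theorem \ref{thm:complete}. The
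function $\chi$ in \eqref{eq:ineq} vanishes outside
$(\bar c(\theta),\infty)\subseteq R_{(a)}\cap R_{(b)}$. Under a DGP with
parameter $\theta$, Lemma \ref{lem:mono}(3) thus gives $r=\chi(U_a)\chi(U_b)$.
Under IID, $U_a$ and $U_b$ are i.i.d.\ given $(W,H)$, so $\E[r\mid W,H]$ is a
square. This proves the inequalities.

Steps 1--3 prove (i), and Steps 4 and 5 prove (ii). The static model needs only
Steps 3 and 5. Let $\theta$ be an admissible solution to \eqref{eq:system}, and
put $\kappa:=\gamma-\gamma_0$ and $\eta:=\beta-\beta_0$.

\textbf{Step 1 (Density of the residuals).} If $e_a(\theta)$ and $e_b(\theta)$
exceed $\bar c(\theta)$, then $Y_a$ and $Y_b$ are positive, and
\begin{equation}\label{eq:shear}
U_a=e_a(\theta)+\kappa Y_{a-1}+X_a^\top\eta,\qquad
U_b=e_b(\theta)+\kappa Y_a+X_b^\top\eta,
\end{equation}
with $Y_a=e_a(\theta)+\gamma Y_{a-1}+X_a^\top\beta$. This change of variables has
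unit Jacobian. Given $H$, the law of $(e_a(\theta),e_b(\theta))$ on
$(\bar c(\theta),\infty)^2$ therefore has a continuous density $\tilde\rho$,
namely $\rho$ evaluated at \eqref{eq:shear}.

Take $\bs=(1,2)$ and $\bt=(2,1)$ if $T=2$, and $\bs=(1,2,3)$ and $\bt=(1,3,2)$
otherwise. By the moment equalities and Lemma \ref{lem:dense}, the laws of
$(e_\bs(\theta),V)$ and $(e_\bt(\theta),V)$ agree on $R_\bs\cap R_\bt$. This set
contains $(\bar c(\theta),\infty)^2$ in the first case and
$R_{(1)}\times(\bar c(\theta),\infty)^2$ in the second. Also,
$e_1(\theta)\in R_{(1)}$ exactly when $Y_1>0$. Hence $\tilde\rho$ is symmetric
for almost all $H$ with $Y_{a-1}>0$.

Next apply Lemma \ref{lem:dense} to the sum of the laws of $(e_a(\theta),H)$ and
$(e_b(\theta),H)$. With the Cauchy--Schwarz inequality, it extends the moment
inequalities to all bounded measurable $\chi(v,H)$ that vanish for
$v\leqslant\bar c(\theta)$. Take $\chi$ to be the product of
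$\mathbf 1\{v>\bar c(\theta)\}$, the indicator of an event determined by $H$, and
the difference of the indicators of two rational intervals of equal length. There
are countably many pairs of intervals, so the resulting conditional inequalities
hold simultaneously for almost all $H$. Shrinking the intervals gives, for almost
all $H$ with $Y_{a-1}>0$,
\begin{equation}\label{eq:psd}
\tilde\rho(v,v)+\tilde\rho(v',v')-2\tilde\rho(v,v')\geqslant0\quad
\text{for all }v,v'>\bar c(\theta).
\end{equation}

\textbf{Step 2 ($\kappa=0$).} Suppose that $\kappa\neq0$, and define
\begin{align*}
v^\circ&:=(1-\gamma)Y_{a-1}-X_a^\top\beta+(X_a-X_b)^\top\eta/\kappa,\\
u^\circ&:=(1-\gamma_0)Y_{a-1}-X_a^\top\beta_0+(X_a-X_b)^\top\eta/\kappa .
\end{align*}
Since $\gamma<1$, there is $y^\circ(X)\geqslant0$ such that
$v^\circ>\bar c(\theta)$ whenever $Y_{a-1}>y^\circ$. Fix such an $H$ at which the
conclusions of Step 1 hold. By \eqref{eq:shear}, for small $x$ and $x'$,
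\begin{equation}\label{eq:local}
\tilde\rho(v^\circ+x,v^\circ+x')=\rho(u^\circ+x,\;u^\circ+x'+\kappa x).
\end{equation}
Put $\Lambda:=\partial_1\partial_2\rho(u^\circ,u^\circ)$ and
$\Delta(x):=\rho(u^\circ+x,u^\circ)-\rho(u^\circ,u^\circ)$. Symmetry of $\rho$ and
continuity of its cross derivative give, as $(x,x')\to0$,
\begin{equation}\label{eq:taylor}
\rho(u^\circ+x,u^\circ+x')=\rho(u^\circ,u^\circ)+\Delta(x)+\Delta(x')
+xx'(\Lambda+o(1)).
\end{equation}
Insert \eqref{eq:local} and \eqref{eq:taylor} into
$\tilde\rho(v^\circ+x,v^\circ)=\tilde\rho(v^\circ,v^\circ+x)$. This gives
$\Delta(\kappa x)+\kappa x^2(\Lambda+o(1))=0$, that is,
\[
\Delta(x)=-\Lambda x^2/\kappa+o(x^2).
\]
At $v=v^\circ$ and $v'=v^\circ+x$, the left side of \eqref{eq:psd} therefore
equals
\[
\Delta((1+\kappa)x)-\Delta(x)+(1+\kappa)\Lambda x^2+o(x^2)=-\Lambda x^2+o(x^2).
\]
Thus $\Lambda\leqslant0$ almost surely on $\{Y_{a-1}>y^\circ\}$, contradicting
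Lemma \ref{lem:flat}.

\textbf{Step 3 ($\eta=0$).} Now $e_t(\theta)=\max\{U_t,c_t\}-X_t^\top\eta$. By
\eqref{eq:resid}, for all $v$ above a level that depends only on $V$,
\[
\bbP(e_t(\theta)>v\mid V)=\bbP(U_1>v+X_t^\top\eta\mid V).
\]
The equalities with $k=1$ and Lemma \ref{lem:dense} show that, for large $v$, the
left side does not depend on $t$. The conditional distribution function of $U_1$
is strictly increasing. So $X_t^\top\eta$ does not depend on $t$, and Assumption
\ref{as:rank} gives $\eta=0$.

\textbf{Step 4 ($h_\gamma=0$).} Let $h=(h_\gamma,h_\beta^\top)^\top$ be as in
(ii). By \eqref{eq:info}, $h^\top S$ is orthogonal to $\cM$. Suppose that
$h_\gamma\neq0$. Take a rational $L$ and an antisymmetric, continuously
differentiable $\psi$ with compact support in $(L,\infty)^2$. Let $\cE$ be an
event determined by $H$ on which $X$ is bounded and $\bar c(\theta_0)<L$. Put
\[
m(Z,\theta):=\mathbf 1_\cE\,\psi(e_a(\theta),e_b(\theta)).
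\]
If the data are generated from $Q$ and an admissible $\theta$ near $\theta_0$,
then $m=\mathbf 1_\cE\psi(U_a,U_b)$ by Lemma \ref{lem:mono}(3). This changes sign
when $U_a$ and $U_b$ are swapped. So it has mean zero, and
$m(\cdot,\theta_0)\in\cM$ by Theorem \ref{thm:complete}. Applying \eqref{eq:info}
to $m$ gives
\[
\E\big[\mathbf 1_\cE\big(D_a^\top h\,\partial_1\psi(U_a,U_b)
+D_b^\top h\,\partial_2\psi(U_a,U_b)\big)\big]=0 .
\]
The variable $D_a^\top h$ is determined by $H$. On $\cE$ and the support of
$\psi$, we have $D_b^\top h=D_a^\top h+h_\gamma(U_a-u^\circ)$, where now
\[
u^\circ:=(1-\gamma_0)Y_{a-1}-X_a^\top\beta_0+(X_a-X_b)^\top h_\beta/h_\gamma .
\]
Condition on $H$ and integrate by parts. Let $\cE$ and $L$ vary, and let $\psi$
range over a countable dense family. It follows that, for almost all $H$, the
continuous function
\[
D_a^\top h\,(\partial_1\rho+\partial_2\rho)(u,u')
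+h_\gamma(u-u^\circ)\,\partial_2\rho(u,u')
\]
is symmetric on $(\bar c(\theta_0),\infty)^2$. The first term is symmetric
already, so
\[
(u-u^\circ)\,\partial_2\rho(u,u')=(u'-u^\circ)\,\partial_2\rho(u',u).
\]
Once $Y_{a-1}$ exceeds some $y^\circ(X)$, we have $u^\circ>\bar c(\theta_0)$ and
may set $u'=u^\circ$. Then $\partial_2\rho(\cdot,u^\circ)$ vanishes near
$u^\circ$, and so $\partial_1\partial_2\rho(u^\circ,u^\circ)=0$. This contradicts
Lemma \ref{lem:flat}.

\textbf{Step 5 ($h_\beta=0$).} Let $\cE$ be an event determined by $V$ on which
$\|V\|\leqslant L$. Let $\psi$ be bounded, nondecreasing, and nonconstant, with a
bounded continuous derivative. Let it vanish below $L(\|\beta_0\|+1)$. Put
$m:=\mathbf 1_\cE\{\psi(e_s(\theta))-\psi(e_t(\theta))\}$. By Lemma
\ref{lem:mono}(3), equation \eqref{eq:info} applies to $m$. By Lemma
\ref{lem:dense}, $m(\cdot,\theta_0)$ lies in the closed span of the moments with
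$k=1$, to which $h^\top S$ is orthogonal by \eqref{eq:info}. Since $h_\gamma=0$,
we obtain
\[
\E\big[\mathbf 1_\cE\,(X_s-X_t)^\top h_\beta\;\E[\psi'(U_1)\mid V]\big]=0 .
\]
The inner expectation is positive, and $\cE$, $L$, $s$, and $t$ are arbitrary.
Assumption \ref{as:rank} gives $h_\beta=0$.
\end{proof}

\begin{proof}[\textsc{Proof of Lemma \ref{lem:flat}}]
Suppose not. By \eqref{eq:cross}, $\bar f_W'(u^\circ)=0$ almost surely on
$\{Y_{a-1}>y^\circ\}$. Condition on $W$ if $T\geqslant3$, and on $(X,\alpha)$ if
$T=2$. In both cases $\bar f_W$, $\zeta$, and $y^\circ$ are fixed, and the support
of $Y_{a-1}$ contains a half-line. The closed set
\[
\{y:y\leqslant y^\circ\text{ or }\bar f_W'((1-\gamma_0)y+\zeta)=0\}
\]
has conditional probability one, so it contains that support. Since $\gamma_0<1$,
$\bar f_W$ is constant on a half-line. This is impossible for a strictly positive
density.
\end{proof}

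\section{Proofs for Section \ref{sec:efficiency}}\label{app:efficiency}

\subsection{Proof of Theorem \ref{thm:bound}}

If $h^\top\cI h=0$, then $h^\top S$ is orthogonal to $\cM$. By \eqref{eq:info}
and Theorem \ref{thm:ident}(ii), this implies $h=0$. So $\cI$ is nonsingular.

By Lemmas \ref{lem:tilt} and \ref{lem:score}, the model contains paths with
scores
\[
\varsigma=h^\top S+\E[g\mid Z]-\E[g],\qquad g\in\cC .
\]
Here $h$ is arbitrary, except that $h_\gamma\geqslant0$ in the dynamic model with
$\gamma_0=0$. These scores form a convex cone. A mean-zero $\phi\in L^2(P)$ is
orthogonal to all the functions $\E[g\mid Z]-\E[g]$ exactly when \eqref{eq:orth}
holds. By the proof of Theorem \ref{thm:complete}, this is equivalent to
$\phi\in\cM$. The closed span of these functions is thus the orthogonal
complement of $\cM$ among mean-zero functions. It contains the coordinates of
$S-\tS$. Hence the coordinates of $\cI^{-1}\tS$ lie in the closed span of the
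scores, and $\E[\cI^{-1}\tS\varsigma]=h$. Fact (F3) in Appendix \ref{app:tools}
gives both claims.\qed

\subsection{Proof of Theorem \ref{thm:estimator}}

By \eqref{eq:scale}, $\mathbf m$ and its first two derivatives are bounded in
norm by $1$, $N$, and $N^2$, whatever the value of $J_n$. The same holds for
$\mathbf r$. Computing second moments shows that $\overline{\mathbf m}(\theta_0)$
and $\overline{\mathbf r}(\theta_0)-\E[\mathbf r(Z,\theta_0)]$ have norm
$O_\bbP(n^{-1/2})$.

\textbf{Step 1 (Preliminary estimator).} Define $\Gamma$ in the same way as
$\Gamma_n$, but with expectations and all $j\geqslant1$. It is continuous, and by
Theorem \ref{thm:ident}(i) its only zero in $\Theta$ is $\theta_0$. Each $m_j$
and $r_j$ is bounded and continuous on the compact set $\Theta$, so it obeys a
uniform law of large numbers. The bounds $2^{-j}$ then give
$\sup_\Theta|\Gamma_n-\Gamma|\to_\bbP0$. Hence $\widetilde\theta\to_\bbP\theta_0$.

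Since $\E[\mathbf r(Z,\theta_0)]\geqslant0$, we have
\[
\|\overline{\mathbf m}(\widetilde\theta)\|\leqslant\Gamma_n(\widetilde\theta)
\leqslant\Gamma_n(\theta_0)=O_\bbP(n^{-1/2}).
\]
By Theorem \ref{thm:ident}(ii), there is a fixed $J$ for which the expected
Jacobian $G^{(J)}$ of the first $J$ moments has full column rank. The first $J$
coordinates of
$\overline{\mathbf m}(\widetilde\theta)-\overline{\mathbf m}(\theta_0)$ equal
$(G^{(J)}+o_\bbP(1))(\widetilde\theta-\theta_0)$. Thus
$\widetilde\theta-\theta_0=O_\bbP(n^{-1/2})$.

\textbf{Step 2 (Population weights).} Let $G_n$ be the expected Jacobian of
$\mathbf m$, and let $\Omega_n:=\E[\mathbf m\mathbf m^\top]$, both at $\theta_0$.
By \eqref{eq:info}, $-G_n=\E[\mathbf m\tS^\top]$. Therefore
$A_n:=-(\Omega_n+\lambda_n\mathrm{Id})^{-1}G_n$ minimizes
\[
\E\|\tS-A^\top\mathbf m\|^2+\lambda_n\|A\|^2 .
\]
The minimum tends to zero. Indeed, $\tS$ can be approximated arbitrarily well by
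a fixed finite combination of the $m_j$, and such a combination is eventually
available with a vanishing penalty. Hence
\begin{equation}\label{eq:ridge}
A_n^\top\mathbf m\to\tS\text{ in }L^2(P),\qquad
\|A_n\|=o(\lambda_n^{-1/2}),\qquad -A_n^\top G_n\to\cI .
\end{equation}

\textbf{Step 3 (Estimated weights).} Step 1, the derivative bounds, and
$\E[N^2]<\infty$ give
\begin{gather*}
\|\widehat G-G_n\|+\|\widehat\Omega-\Omega_n\|=O_\bbP(n^{-1/2}),\\
\|\overline{\mathbf m}(\widetilde\theta)-\overline{\mathbf m}(\theta_0)
-G_n(\widetilde\theta-\theta_0)\|=O_\bbP(n^{-1}).
\end{gather*}
Put $\widehat A:=-(\widehat\Omega+\lambda_n\mathrm{Id})^{-1}\widehat G$. Then
\[
\widehat A-A_n=-(\widehat\Omega+\lambda_n\mathrm{Id})^{-1}
\big\{\widehat G-G_n+(\widehat\Omega-\Omega_n)A_n\big\},
\]
which has norm $O_\bbP((n\lambda_n^3)^{-1/2})=o_\bbP(1)$. Combining these bounds
with \eqref{eq:ridge} gives $\widehat\cI=-\widehat A^\top\widehat G\to_\bbP\cI$
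and
\begin{align*}
\sqrt n\,\widehat A^\top\overline{\mathbf m}(\widetilde\theta)
&=\sqrt n\,A_n^\top\overline{\mathbf m}(\theta_0)
+A_n^\top G_n\sqrt n(\widetilde\theta-\theta_0)+o_\bbP(1)\\
&=\frac1{\sqrt n}\sum_{i=1}^n\tS(Z_i)
-\cI\sqrt n(\widetilde\theta-\theta_0)+o_\bbP(1).
\end{align*}
The last line uses that $A_n^\top\mathbf m-\tS$ has mean zero and vanishing
variance. Since $\widehat\theta=\widetilde\theta+\widehat\cI^{-1}\widehat A^\top
\overline{\mathbf m}(\widetilde\theta)$, the stated expansion follows.

\textbf{Step 4 (Regularity).} Take any path, with direction $h$ and score
$\varsigma$. Lemma \ref{lem:info} gives $\E[m_j\varsigma]=\E[m_jS]^\top h$ for all
$j$, and so $\E[\tS\varsigma]=\cI h$. By Le Cam's third lemma,
$\sqrt n(\widehat\theta-\theta_0)\rightsquigarrow\cN(h,\cI^{-1})$ under
$P_{1/\sqrt n}$.\qed

\subsection{Proof of Theorem \ref{thm:stationary}}

By Lemma \ref{lem:mono}(3), the moments with $k=1$ have mean zero under STA.
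Steps 3 and 5 in the proof of Theorem \ref{thm:ident} use only these moments and
the equality of the marginal laws of the $U_t$. Appendix \ref{app:tools} does not
use exchangeability. Identification, nonsingularity of $\cI$, and Theorem
\ref{thm:estimator} therefore follow as before.

For the lower bound, fix $h\in\R^K$ and a mean-zero $g\in L^2(P)$ orthogonal to
$\cM_1$. We construct a path in STA with direction $h$ and score $h^\top S+g$.
These scores form a linear space that contains the coordinates of $\tS$, so (F3)
then completes the proof.

\textbf{Step 1 (Perturbation).} Let $d:=\max_tX_t^\top h$ and
$S_0:=\E[\sum_t\ell_t\mid Z]$. Adding $\delta d$ to the fixed effect gives a path
with direction zero and score $dS_0$, by (F1) and (F2). By Lemma \ref{lem:info},
$dS_0$ is orthogonal to $\cM_1$. So is the mean-zero function $g_1:=g+dS_0$.

The measure $\nu_\delta:=(1+\delta g_1)^-Q$ has mass at most
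$\delta^2\E[g_1^2\mathbf 1\{|g_1|>1/\delta\}]=o(\delta^2)$. Let $\bar\nu_\delta$
be the sum of its images under all permutations of $u$. Then
$(1+\delta g_1)Q+\bar\nu_\delta$ is nonnegative. Let $Q_\delta^\circ$ be its
normalization. It is within $o(\delta^2)$ of $(1+\delta g_1)^+Q$ in total
variation. Since $|\sqrt{(1+x)^+}-1|\leqslant|x|$, dominated convergence shows
that $Q_\delta^\circ$ is DQM with score $g_1$.

\textbf{Step 2 (Restoring stationarity).} Every moment with $k=1$ integrates to
zero at $\beta_0$ under both $(1+\delta g_1)Q$ and $\bar\nu_\delta$. By Lemma
\ref{lem:dense}, under $Q_\delta^\circ$ the conditional laws of $U_s$ and $U_t$
given $X$ agree above $\max\{c_s,c_t\}$. Let $F$ be the conditional law of the
shock with the smallest $c_t$. Whenever $U_t\leqslant c_t$, replace $U_t$ by an
independent draw from $F$ conditioned on $(-\infty,c_t]$. Redrawing censored
values is a familiar device in sharpness proofs, such as those of Khan et al.\
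(2016). Under the resulting law $Q_\delta$, $U$ is absolutely continuous given
$X$ and all its marginals equal $F$. The outcomes $Y_t$ at $\beta_0$ are
unchanged.

\textbf{Step 3 (Moving the parameter).} Generate data with parameter
$\beta_0+\delta h$, fixed effect $-\delta d$, and regressors and errors drawn
from $Q_\delta$. This DGP belongs to STA. Because $d\geqslant X_t^\top h$, its
outcomes are
\[
\max\{0,\,Y_t-\delta(d-X_t^\top h)\}.
\]
These are functions of the data generated at $\beta_0$. Their law is thus
unchanged if we use $Q_\delta^\circ$ in place of $Q_\delta$. It is the law
obtained at $\beta_0$ from $Q_\delta^\circ$ after translating each $U_t$ by
$\delta(X_t^\top h-d)$. Translations act on square roots of densities as a
strongly continuous group of $L^2$ isometries. Together with (F1), this shows
that the translated family is DQM with score
$g_1+\sum_t(X_t^\top h-d)\ell_t$. By (F2), the score of the observed data is
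$g_1+h^\top S-dS_0=h^\top S+g$.\qed

\section{Tools}\label{app:tools}

\subsection{An Approximation Lemma}

\begin{lem}[\textbf{Weighted Trigonometric Approximation}]\label{lem:dense}
Let $\mu$ be a finite Borel measure on a Euclidean space, and let $w\geqslant0$
be bounded and measurable. The span of $\{w\psi:\psi\in\cT\}$ is dense among the
elements of $L^2(\mu)$ that vanish on $\{w=0\}$. Two finite measures that give
the same integral to each $w\psi$ agree on $\{w>0\}$.
\end{lem}

\begin{proof}
If $f$ is orthogonal to all $w\psi$, then the Fourier transform of the finite
signed measure $fw\mu$ vanishes at rational points. By continuity it vanishes
everywhere, so $fw=0$ $\mu$-almost everywhere. For the second claim, apply the
same argument to $w$ times the difference of the two measures.
\end{proof}

\subsection{Scores and Lower Bounds}

We use three published results.
\begin{itemize}
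\item[(F1)] If the square root of a density is continuously differentiable in a
Euclidean parameter at every sample point, and the Fisher information is finite
and continuous, then the family is DQM with the usual score (van der Vaart, 1998,
Lemma 7.6).
\item[(F2)] If a family is DQM with score $\varsigma$, then the laws of a fixed
measurable function $Z$ are DQM with score $\E[\varsigma\mid Z]$ (Le Cam and
Yang, 1988).
\item[(F3)] Suppose that the scores of a family of paths form a convex cone. Let
$\varphi$ have coordinates in the closed span of that cone, with
$\E[\varphi\varsigma]=h$ along each path. Then claims (i) and (ii) of Theorem
\ref{thm:bound} hold with $\E[\varphi\varphi^\top]$ in place of $\cI^{-1}$ (van
der Vaart, 1998, Theorems 25.20 and 25.21). These results involve the model only
through the paths and the parameter values along them.
\end{itemize}

\begin{lem}[\textbf{Scores}]\label{lem:score}
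Let Assumptions \ref{as:smooth} and \ref{as:int} hold, and let $g\in\cC$. The
laws of $Z$ generated by $\theta_0+\delta h$ and $Q_{\delta,g}$ are DQM with
score $h^\top S+\E[g\mid Z]-\E[g]$.
\end{lem}

\begin{proof}
Under $\theta$ and $Q$, the density of $(Y_1^*,\dots,Y_T^*)$ given $V$ is
$q(u(y^*;\theta)\mid V)$, where
$u_t(y^*;\theta):=y_t^*-\gamma(y^*_{t-1})^+-X_t^\top\beta$ and $y_0^*:=Y_0$. It is
positive and continuously differentiable in $\theta$, with score
$\sum_tD_t\ell_t$. For fixed $(V,U)$, the outcomes are continuous in $\theta$. In
the dynamic model, $U_t\leqslant e_t(\theta_0)\leqslant CN$. So in both models
$\|D_t\|\leqslant CN$ uniformly for $\theta$ near $\theta_0$, where $N$ is
computed at $\theta_0$. By Assumption \ref{as:int} and dominated convergence, the
Fisher information is continuous, and (F1) applies.

Replacing $Q$ by $Q_{\delta,g}$ multiplies the square root of the density by
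\[
\tau_\delta:=\Big(\frac{1+\delta g(u(y^*;\theta_0+\delta h),V)}
{1+\delta\E[g]}\Big)^{1/2}.
\]
The ratio $(\tau_\delta-1)/\delta$ is uniformly bounded and converges pointwise
to $(g-\E[g])/2$. The laws of $(V,Y^*)$ are thus DQM with score
$h^\top\sum_tD_t\ell_t+g-\E[g]$. Now apply (F2).
\end{proof}

\begin{lem}[\textbf{Information Equality}]\label{lem:info}
Let Assumptions \ref{as:smooth} and \ref{as:int} hold. For $\theta$ near
$\theta_0$, let $m(Z,\theta)$ be bounded and continuously differentiable in
$\theta$, with $\|\nabla_\theta m\|\leqslant CN$. If
$\int m(\cdot,\theta_0+\delta h)\,dP_\delta=0$ along a path with score
$\varsigma$, then $\E[\nabla_\theta m]^\top h=-\E[m\varsigma]$ at $\theta_0$. In
particular, if $m(Z,\theta)$ has mean zero under $\theta$ and $Q$ for all
admissible $\theta$ near $\theta_0$, then
\begin{equation}\label{eq:info}
\E[\nabla_\theta m(Z,\theta_0)]=-\E[m(Z,\theta_0)S].
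\end{equation}
\end{lem}

\begin{proof}
We have
\[
0=\int\frac{m(\cdot,\theta_0+\delta h)-m(\cdot,\theta_0)}{\delta}\,dP
+\int m(\cdot,\theta_0+\delta h)\,\frac{d(P_\delta-P)}{\delta}.
\]
The first term tends to $\E[\nabla_\theta m]^\top h$ by dominated convergence.
DQM implies that $(P_\delta-P)/\delta\to\varsigma P$ in total variation, so the
second term tends to $\E[m\varsigma]$. For \eqref{eq:info}, use Lemma
\ref{lem:score} with $g=0$ and note that the admissible directions $h$ span the
parameter space.
\end{proof}

\end{document}
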